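\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\DeclareMathOperator{\Reg}{Reg}

\title[Failure of Carleson's theorem]{Failure of Carleson's theorem on generic tori and convex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Carleson operators are known to be bounded on very general spaces. The theorem they were designed to prove, almost everywhere convergence of the expansion in eigenfunctions of the Laplacian, has remained confined to dimension one. We show that it fails in every higher dimension. For a generic smooth metric near the flat metric on $\T^d$, $d\ge2$, the expansion of a generic continuous function diverges almost everywhere. If $d\geq 3$, the Rademacher--Menshov condition for convergence cannot be weakened for generic such metrics. On a generic smooth strictly convex planar domain, the Dirichlet expansion of a generic continuous function diverges almost everywhere near the boundary.
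\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Carleson's theorem \cite{Car,Hunt} can be read in two ways. It is a bound for a maximally modulated singular integral. In this form it has been extended to polynomial modulations \cite{Lie,ZK} and, by Becker, van Doorn, Jamneshan, Srivastava and Thiele \cite{BDJST}, to axiomatically defined modulations on doubling metric measure spaces. It is also a convergence theorem: the expansion of a square integrable function in eigenfunctions of the Laplacian on the circle converges almost everywhere.

The second reading makes sense on a closed Riemannian manifold, and on a smooth bounded domain with Dirichlet boundary conditions. Let $\varphi_i$ be an orthonormal basis with $-\Delta\varphi_i=\mu_i\varphi_i$ and put
\[
S_\mu f=\sum_{\mu_i\le\mu}\langle f,\varphi_i\rangle\varphi_i,\qquad S^*f=\sup_\mu|S_\mu f|.
\]
If $R>0$ and $R^2$ is not an eigenvalue, then
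\[
S_{R^2}f=\frac1\pi\int_\R\cos(t\sqrt{-\Delta})f\,\frac{\sin Rt}{t}\,dt .
\]
Thus $S^*$ is a Carleson operator acting in the time variable on solutions of the wave equation.

Luzin's problem for eigenfunction expansions asks whether $S_\mu f\to f$ almost everywhere for all $f\in L^2$. See \cite{AIN} for a survey of this circle of questions. By the Rademacher--Menshov theorem and Weyl's law, convergence holds if
\begin{equation}\label{rm}
\sum_i\log^2(2+\mu_i)\,|\langle f,\varphi_i\rangle|^2<\infty,
\end{equation}
see \cite{Mea}. To our knowledge, the problem has not been decided for any manifold or smooth domain of dimension at least two.

We show that the answer is negative in every such dimension, even for continuous functions, and that in two classical settings the negative answer is the typical one. The reason is as follows. At a high frequency $k$, and near a resonant invariant torus of the geodesic or billiard flow, the Laplacian acts on slowly varying amplitudes like a Schr\"odinger operator. A perturbation of the geometry of size $k^{-2}$ gives this operator any prescribed potential. We construct potentials with very large maximal partial sums, and we use KAM theory to find the required tori near every geometry under consideration.

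We turn to the precise statements. Let $\T=\R/2\pi\Z$. Functions are complex valued, and $|\cdot|$ denotes Lebesgue measure. A subset of a Baire space is \emph{residual} if it contains a countable intersection of open dense sets. The smooth Riemannian metrics on $\T^d$ form a Baire space in the $C^\infty$ topology.

\begin{theorem}[torus divergence]\label{thm-torus}
Let $d\ge2$. The flat metric on $\T^d$ has an open neighbourhood $\mathcal U$ with the following property. For every metric in a residual subset of $\mathcal U$, there is a residual set of $f\in C(\T^d)$ such that
\[
S^*f(x)=\infty\qquad\text{for almost every }x\in\T^d .
\]
\end{theorem}

For a continuous nondecreasing $w:[0,\infty)\to[1,\infty)$, let $H_w$ be the Hilbert space with norm $(\sum_i w(\mu_i)|\langle f,\varphi_i\rangle|^2)^{1/2}$. In dimension at least three, \eqref{rm} is best possible.

\begin{theorem}[sharp Weyl multiplier]\label{thm-weyl}
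Let $d\ge3$ and $w(\mu)=o(\log^2\mu)$ as $\mu\to\infty$. For every metric in a residual subset of $\mathcal U$, there is a residual set of $f\in H_w$ such that $S^*f=\infty$ almost everywhere.
\end{theorem}

Our third theorem concerns the Euclidean Laplacian. Let $\mathcal K$ be the set of bounded convex domains in $\R^2$ with smooth boundary of positive curvature. Support functions identify $\mathcal K$ with an open subset of $C^\infty(\T,\R)$, so it is a Baire space. A neighbourhood basis of $\Omega$ is given by the domains bounded by normal graphs over $\partial\Omega$ of small $C^N$ norm, $N\ge2$. We write $C_0(\Omega)$ for the continuous functions vanishing at the boundary.

A vector $\omega\in\R^d$ is \emph{Diophantine} if $|\omega\cdot n|\ge c|n|^{-C}$ for some $c,C>0$ and all $0\ne n\in\Z^d$. A \emph{Diophantine curve} of $\Omega\in\mathcal K$ consists of an angle $\omega\in(0,2\pi)$ with $(\omega,2\pi)$ Diophantine and a counterclockwise diffeomorphism $Y_0:\T\to\partial\Omega$ such that $(Y_0(\theta+j\omega))_{j\in\Z}$ is a billiard trajectory for every $\theta$. Its \emph{lines} are the oriented lines from $Y_0(\theta-\omega)$ to $Y_0(\theta)$. A point is \emph{regular} for the curve if its signed distance to these lines, as a function of $\theta$, has exactly two zeros, both simple, and the two corresponding lines are transversal. This is an open condition. If the lines envelop a convex caustic of positive curvature, then all points outside the caustic are regular. Let $\Reg(\Omega)$ be the set of points of $\Omega$ that are regular for some Diophantine curve.

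\begin{theorem}[domain divergence]\label{thm-domain}
For every $\Omega$ in a residual subset of $\mathcal K$, there is a residual set of $f\in C_0(\Omega)$ whose Dirichlet expansion satisfies
\[
S^*f(x)=\infty\qquad\text{for almost every }x\in\Reg(\Omega).
\]
The set $\Reg(\Omega)$ contains all points of $\Omega$ sufficiently close to the boundary.
\end{theorem}

We do not decide the problem for the flat torus itself, that is, for spherical partial sums of multiple Fourier series. Theorem \ref{thm-torus} shows that a positive answer there would be unstable under smooth perturbations. There is no conflict with \cite{BDJST}, because in dimension at least two the kernel of $S_\mu$ is not a modulated Calder\'on--Zygmund kernel.

Let us describe the earlier work closest to ours. On the positive side, Riesz means of every positive order converge almost everywhere on $L^2$ \cite{Hor1}. The theory of \cite{BDJST} has been applied to ergodic theorems in \cite{BJT}, and convergence on the circle has been announced for $L\log L$ \cite{OAI}. The classical negative results for eigenfunction expansions concern norm convergence in $L^p$ with $p\ne2$ \cite{Fef,KST} and almost everywhere convergence with $p<2$, see \cite{AIN}. Divergence in $L^2$ is classical for general orthonormal systems and for rearrangements, see \cite{Ole}; our Section \ref{sec-star} uses a variant of Menshov's example based on the Hilbert matrix. Here we may choose neither the system nor its order. A relative of our one-dimensional construction is Mnatsakanyan's lower bound \cite{Mna} for maximal partial sums of Malmquist--Takenaka series.

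Several tools come from spectral geometry. The realization of graph Laplacians by differential operators follows Colin de Verdi\`ere \cite{CdV2}. Quasimodes on invariant tori go back to \cite{KR,CdV1,Laz2}, and effective Schr\"odinger operators on resonant tori appear for example in \cite{AM,ALM}. Lemma \ref{lindstedt} uses the factorization of Levi and Moser \cite{LM}, and Lemma \ref{rellich} is a version of the inclusion bounds of Barnett and Hassell \cite{BH}.

\section{Proof of the divergence theorems, overview}\label{sec-overview}

We construct Schr\"odinger operators with large maximal partial sums in Propositions \ref{circle-model} and \ref{planar-model}. We implant them in the high frequency spectrum in Propositions \ref{torus-perturbation} and \ref{domain-perturbation}. A category argument at the end of this section then gives the theorems. Each of the remaining three sections relies only on the introduction and the present section.

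\subsection{Models}
A \emph{model of height $K$} on $\T^r$ consists of a real potential $W\in C^\infty(\T^r)$, a number $\kappa>0$, real numbers $E_1,\dots,E_m$, and functions $b_1,\dots,b_m\in C^\infty(\T^r)$ with partial sums $B_J=b_1+\dots+b_J$, such that
\begin{equation}\label{m1}
E_{j+1}\ge E_j+2\kappa,\qquad \|(-\Delta_y+W-E_j)b_j\|_2\le\frac{\kappa}{m^2},\qquad \|B_J\|_2\le2
\end{equation}
for all admissible $j$ and $J$, and
\begin{equation}\label{m2}
\big|\{y\in\T^r:\max_J|B_J(y)|\le K\}\big|\le1/K .
\end{equation}
Here $\Delta_y$ is the flat Laplacian. The next two propositions are proved in Section \ref{sec-models}.

\begin{proposition}[circle model]\label{circle-model}
There are models of arbitrarily large height on $\T$ for which some $b\in C^\infty(\T)$ satisfies $|b|\le1$ and $\|b-B_m\|_2\le1/m$.
\end{proposition}

\begin{proposition}[planar model]\label{planar-model}
For every large $m$ there is a model on $\T^2$ with $m$ functions and height $(\log m)/50$. For every $N$, the quantities $1/\kappa$, $|E_j|$, $\|W\|_{C^N}$ and $\|b_j\|_{C^N}$ are at most $m^{C_N}$, where $C_N$ depends only on $N$.
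\end{proposition}

\subsection{Perturbing the geometry}
We treat the three theorems in parallel. A \emph{geometry} is a smooth metric on $\T^d$ or a domain $\Omega\in\mathcal K$, and $\cX$ is the corresponding space $C(\T^d)$, $H_w$ or $C_0(\Omega)$. Let $D=\T^d$ in the first two cases, and let $D$ be a closed disc in the third. For $K\ge1$, let $\cO(D,K)$ be the set of geometries whose underlying space contains $D$ and for which some $f$ in the open unit ball of $\cX$ satisfies
\begin{equation}\label{bad}
\big|\{x\in D:S^*f(x)\le K\}\big|<1/K .
\end{equation}

\begin{proposition}[torus perturbation]\label{torus-perturbation}
Let $g$ be a smooth metric on $\T^d$, $d\ge2$. Assume that there are a Diophantine $\omega\in\R^d$ and a smooth diffeomorphism $U$ of $\T^d$ such that all curves $t\mapsto U(x+t\omega)$ are geodesics. Let $\cX=C(\T^d)$, or let $d\ge3$ and $\cX=H_w$ with $w(\mu)=o(\log^2\mu)$. Then $g$ lies in the closure of $\cO(\T^d,K)$ for every $K$.
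\end{proposition}

\begin{proposition}[domain perturbation]\label{domain-perturbation}
Let $\Omega\in\mathcal K$ and let $D\subset\Omega$ be a closed disc consisting of regular points for one Diophantine curve. Then $\Omega$ lies in the closure of $\cO(D,K)$ for every $K$.
\end{proposition}

These are proved in Sections \ref{sec-torus} and \ref{sec-domain}. Their hypotheses are supplied by two classical results of KAM theory.
\begin{itemize}
\item[(K1)] The hypothesis on $g$ in Proposition \ref{torus-perturbation} holds throughout an open neighbourhood $\mathcal U$ of the flat metric. This is the smooth case of Kolmogorov's theorem, see \cite{SZ}.
\item[(K2)] Every $\Omega\in\mathcal K$ has Diophantine curves all of whose lines meet the boundary at angles as small as we please. This is Lazutkin's theorem \cite{Laz1,Laz2}.
\end{itemize}
The boundary point $Y_0(\theta)$ lies exactly on the lines with parameters $\theta$ and $\theta+\omega$. Both zeros of the signed distance are simple, since these lines are transversal to $Y_0'(\theta)$. For a curve as in (K2) the two lines are also transversal to each other. Hence all points near $\partial\Omega$ are regular, which is the last assertion of Theorem \ref{thm-domain}.

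\subsection{The category argument}

\begin{lemma}[openness]\label{openness}
For a fixed geometry, the set of $f\in\cX$ satisfying \eqref{bad} is open. Moreover, $\cO(D,K)$ is open.
\end{lemma}

\begin{proof}
If \eqref{bad} holds, there are $\epsilon>0$ and a finite set $\Lambda$ disjoint from the spectrum with
\[
\big|\{x\in D:\max_{\mu\in\Lambda}|S_\mu f(x)|\le K+\epsilon\}\big|<1/K .
\]
So \eqref{bad} persists when these finitely many functions $S_\mu f$ are changed slightly in $L^2(D)$. This gives the first claim, and for domains it allows us to take $f$ compactly supported.

After pulling back to a fixed space, the Dirichlet form and the inner product have coefficients that depend continuously on the geometry in the uniform norm. Hence the resolvent depends continuously on the geometry in operator norm, and so do the projections $S_\mu$, $\mu\in\Lambda$, see \cite{Kato}. For $C(\T^d)$ and $C_0(\Omega)$, the same $f$ therefore works for nearby geometries. For $H_w$ we use $S_{\max\Lambda}f$, computed in the new metric. Its $H_w$ norm varies continuously because $w$ is continuous.
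\end{proof}

\begin{lemma}[generic function]\label{generic-function}
If a geometry lies in $\cO(D,K)$ for all positive integers $K$, then $S^*f=\infty$ almost everywhere on $D$ for a residual set of $f\in\cX$.
\end{lemma}

\begin{proof}
It suffices to show that the open set defined by \eqref{bad} is dense for each $K$. The functions $f_0$ with $S^*f_0$ bounded are dense in $\cX$, as they include the smooth compactly supported functions. Given such $f_0$ and $t>0$, choose an integer $K'\ge K$ with $tK'\ge K+\|S^*f_0\|_\infty$. If $f$ lies in the unit ball and satisfies \eqref{bad} with $K'$, then $f_0+tf$ satisfies it with $K$.
\end{proof}

By (K1), Proposition \ref{torus-perturbation} and Lemma \ref{openness}, each $\cO(\T^d,K)\cap\mathcal U$ is open and dense in $\mathcal U$. With Lemma \ref{generic-function}, this proves Theorems \ref{thm-torus} and \ref{thm-weyl}.

For Theorem \ref{thm-domain}, remove from $\mathcal K$ the boundaries of the open sets $\cO(D,K)$, for all integers $K\ge 1$ and all discs $D$ with rational centre and radius. These boundaries are nowhere dense, so a residual set remains. Let $\Omega$ belong to it, and let $D$ be a rational disc as in Proposition \ref{domain-perturbation}. Then $\Omega$ lies in the closure of each $\cO(D,K)$, hence in $\cO(D,K)$ itself. Countably many such discs cover $\Reg(\Omega)$, and Lemma \ref{generic-function} completes the proof.

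\section{Existence of models}\label{sec-models}

We first show that suitable matrices are imitated by the bottom of the spectrum of a Schr\"odinger operator. We then apply this to a matrix whose graph is a path and to one whose graph is a star.

\subsection{From matrices to potentials}
A \emph{network} in $\T^r$, $r\in\{1,2\}$, consists of the following data.
\begin{itemize}
\item A real symmetric matrix $A=(A_{nn'})_{0\le n,n'<m}$ with simple spectrum and nonpositive off-diagonal entries, and an eigenvector $\psi$ with positive entries.
\item Closed axis parallel boxes $T_0,\dots,T_{m-1}\subset(0,2\pi)^r$, the \emph{wells}.
\item For each pair $e=\{n,n'\}$ with $n\ne n'$ and $A_{nn'}\ne0$, a closed axis parallel box $Q_e$, the \emph{neck}, whose two faces orthogonal to the first axis are $Q_e\cap T_n$ and $Q_e\cap T_{n'}$.
\end{itemize}
Apart from these contacts, the boxes are pairwise disjoint. We say that $M\ge2$ \emph{bounds} the network if it bounds $m$, the entries of $A$ and $\psi$, and the reciprocals of the following quantities: the gaps in the spectrum, the nonzero off-diagonal entries of $-A$, the entries of $\psi$, the side lengths of the boxes, and the distances of the boxes from disjoint boxes and from $\partial(0,2\pi)^r$. Define an isometry $\iota:\R^m\to L^2(\T^r)$ by
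\[
\iota\xi=\sum_n\xi(n)|T_n|^{-1/2}\mathbf 1_{T_n}.
\]

\begin{lemma}[network realization]\label{network}
Let a network be bounded by $M$. Let $|\xi|\le1$, and let $\xi=\xi_1+\dots+\xi_m$ be the decomposition along the eigenspaces of $A$, in increasing order of eigenvalues. Then there are $W,\kappa,E_j,b_j$ satisfying \eqref{m1} and
\begin{equation}\label{close}
\sum_j\|b_j-\iota\xi_j\|_2\le\frac1{2m}.
\end{equation}
The quantities $1/\kappa$, $|E_j|$, $\|W\|_{C^N}$, $\|b_j\|_{C^N}$ are at most $M^{C_N}$ for every $N$.
\end{lemma}

\begin{proof}
Here $C$ denotes absolute constants, and $\epsilon=M^{-C_0}$ with $C_0$ much larger than all of them. Subtracting a multiple of the identity, we assume $A\psi=0$. With $c_e=-A_{nn'}\psi(n)\psi(n')>0$ and entrywise products on the left, we then have
\begin{equation}\label{graph-form}
\langle A(\psi v),\psi\zeta\rangle=\sum_{e=\{n,n'\}}c_e(v_n-v_{n'})(\zeta_n-\zeta_{n'}),\qquad v,\zeta\in\R^m .
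\end{equation}
In particular the eigenvalues $\lambda_j$ of $A$ lie in $[0,M^C]$.

Let $l_e$ be the length of $Q_e$ along the first axis. Let $\sigma_0$ equal $\psi(n)^2/|T_n|$ on $T_n$, equal $\epsilon c_el_e^2/|Q_e|$ on $Q_e$, and equal $\epsilon^2$ elsewhere. Let $\sigma$ be the convolution of $\sigma_0$ with a nonnegative radial mollifier at scale $\epsilon^2$. Then $\epsilon^2\le\sigma\le M^C$, we have $\sigma\ge\sigma_0/4$ on the wells, and $\sigma=\sigma_0$ outside a set $Z$ of measure at most $M^C\epsilon^2$. Put
\[
\phi=\sqrt\sigma,\qquad W=\Delta_y\phi/\phi,\qquad H=-\Delta_y+W .
\]
The form of $H$ at a pair of real functions $\phi v,\phi\zeta$ equals $\cE(v,\zeta)=\int\sigma\nabla v\cdot\nabla\zeta$. In particular $H\ge0$.

Fix $j$ and let $v_n=\xi_j(n)/\psi(n)$. Let $v$ equal $v_n$ on $T_n$ and interpolate affinely along the necks. Extend $v$ to $\T^r$ with supremum and Lipschitz constant at most $M^C$. Since the integral of $\sigma$ outside the wells is at most $M^C\epsilon$,
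\begin{equation}\label{phiv}
\|\phi v-\iota\xi_j\|_2\le M^C\epsilon^{1/2}.
\end{equation}
Let $\zeta$ be smooth and real, with mean $\zeta_n$ on $T_n$. The same observation and Cauchy--Schwarz give
\begin{equation}\label{mass}
\Big|\int\sigma v\zeta-\sum_n\psi(n)^2v_n\zeta_n\Big|\le M^C\epsilon^{1/2}\|\phi\zeta\|_2 .
\end{equation}
Let $F$ equal $\sigma_0\nabla v$ on the necks and vanish elsewhere. The function $|\sigma\nabla v-F|^2/\sigma$ is at most $M^C$ on $Z$ and at most $M^C\epsilon^2$ off $Z$. Hence $\cE(v,\zeta)$ differs from $\int F\cdot\nabla\zeta$ by at most $M^C\epsilon\,\cE(\zeta,\zeta)^{1/2}$. Moreover
\[
\int_{Q_e}F\cdot\nabla\zeta=\epsilon c_e(v_n-v_{n'})(\zeta_{e,n}-\zeta_{e,n'}),
\]
where $\zeta_{e,n}$ is the mean of $\zeta$ on the face $Q_e\cap T_n$. The trace and Poincar\'e inequalities on $T_n$ give $|\zeta_{e,n}-\zeta_n|\le M^C\cE(\zeta,\zeta)^{1/2}$. With \eqref{graph-form}, $A\xi_j=\lambda_j\xi_j$ and \eqref{mass}, we obtain
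\[
\Big|\cE(v,\zeta)-\epsilon\lambda_j\int\sigma v\zeta\Big|\le M^C\epsilon\,\|(H+\epsilon)^{1/2}(\phi\zeta)\|_2 .
\]
By duality, $\|(H+\epsilon)^{-1/2}(H-\epsilon\lambda_j)(\phi v)\|_2\le M^C\epsilon$.

Set $E_j=\epsilon\lambda_j$ and $\kappa=\epsilon/(2M)$. Let $b_j$ be the spectral projection of $\phi v$ to the window $|t-E_j|\le\epsilon M^{-5}$. For $t\ge0$ outside this window, $|t-E_j|^2/(t+\epsilon)\ge M^{-C}\epsilon$. Hence $\|\phi v-b_j\|_2\le M^C\epsilon^{1/2}$. Together with \eqref{phiv} this gives \eqref{close}, and so $\|B_J\|_2\le2$. Also
\[
\|(H-E_j)b_j\|_2\le2\epsilon M^{-5}\le\kappa/m^2 .
\]
The bounds for $W$ are clear from its definition. Those for $b_j$ follow by elliptic regularity from $\|H^lb_j\|_2\le2$ for all $l\ge0$.
\end{proof}

By \eqref{close} and Chebyshev's inequality, outside a set of measure $m^{-2}$ we have
\begin{equation}\label{transfer}
\max_J|B_J|\ge\max_J|\iota(\xi_1+\dots+\xi_J)|-1 .
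\end{equation}

\subsection{The path}
Let $m=2^L$. For $1\le n<m$ define $l(n)$ by $2^{l(n)}\le n<2^{l(n)+1}$. Let $\delta_0$ be the standard basis vector with index $0$.

\begin{lemma}[Haar polynomials]\label{haar}
There is a symmetric tridiagonal $m\times m$ matrix $A$ with simple spectrum and $A_{n,n+1}<0$ for all $n$, such that
\[
\max_{t\in\R}\big|(\mathbf 1_{(-\infty,t]}(A)\delta_0)(n)\big|\ge\tfrac13\,2^{-l(n)/2},\qquad 1\le n<m .
\]
\end{lemma}

\begin{proof}
Give $\{1,\dots,m\}$ the uniform probability measure and let $h_0=1,h_1,\dots,h_{m-1}$ be its orthonormal Haar basis in the usual order. For $n\ge1$, the support of $h_n$ has measure $2^{-l(n)}$. Each of the $m-1$ gaps between neighbouring points is the midpoint of the support of exactly one $h_n$ with $n\geq 1$; call it gap $n$. Place the points on the real line, in order and starting at $0$, so that gap $n$ has length $g_n=\epsilon^{m^n}$. We let $\epsilon\to0$ with $m$ fixed.

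The gaps $1,\dots,n$ split the points into $n+1$ clusters of diameter $O(g_n^m)$, and $h_n$ is constant on each cluster. Let $P_n$ be the polynomial of degree at most $n$ that agrees with $h_n$ at one point of each cluster. These nodes are $g_n$-separated, so Lagrange's formula gives $P_n'=O(g_n^{-n})$ on $[0,1]$. Thus $P_n-h_n=O(g_n^{m-n})$ at all $m$ points, and this tends to zero. By continuity of the Gram--Schmidt process, the orthonormal polynomials $p_n$ of the uniform measure on our points converge, up to sign, to $h_n$.

Let $A$ be the matrix of multiplication by the variable in the basis $p_n$. It has simple spectrum, and it is tridiagonal with $A_{n,n+1}\neq0$. Keep $p_0=1$ and choose the other signs so that these entries are negative. The expression in the lemma is the maximal modulus of an integral of $p_n$ over a half line. It tends to $\frac12 2^{-l(n)/2}$, the corresponding value for $h_n$.
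\end{proof}

\begin{proof}[Proof of Proposition \ref{circle-model}]
The matrix of Lemma \ref{haar} has a positive eigenvector by the Perron--Frobenius theorem. Place intervals $T_0,\dots,T_{m-1}$ in $(0,2\pi)$, in this order and pairwise disjoint, with
\[
|T_0|=L^{-1/2},\qquad |T_n|=(2\pi-2L^{-1/2})\,2^{-l(n)}/L\quad(n\ge1).
\]
Their total length is $2\pi-L^{-1/2}$. With the intervals between consecutive wells as necks, we obtain a network. Apply Lemma \ref{network} to $\xi=L^{-1/4}\delta_0$. On each $T_n$ with $n\ge1$,
\[
\max_J|\iota(\xi_1+\dots+\xi_J)|\ge\tfrac13L^{-1/4}2^{-l(n)/2}|T_n|^{-1/2}\ge L^{1/4}/8 .
\]
By \eqref{transfer}, we obtain \eqref{m2} with $K=L^{1/4}/10$ for large $L$. Finally $\iota\xi=\mathbf 1_{T_0}$, so by \eqref{close} a smooth approximation of this function serves as $b$.
\end{proof}

\subsection{The star}\label{sec-star}
\begin{proof}[Proof of Proposition \ref{planar-model}]
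For $0\le n<m$ and $1\le j\le m$ put
\[
x_n=\frac{\pi n}m,\qquad\theta_j=\pi-\frac{\pi(j-\frac12)}m,\qquad U_{nj}=\frac1{m\sin(\theta_j-x_n)} .
\]
The matrix $U$ is orthogonal. Indeed, its rows are unit vectors because $\sum_j\sin^{-2}\theta_j=m^2$. Distinct rows are orthogonal by the identity
\begin{equation}\label{cot}
\cot a-\cot b=\frac{\sin(b-a)}{\sin a\,\sin b},
\end{equation}
since $\sum_j\cot(\theta_j-x_n)$ does not depend on $n$.

Let $A=U\operatorname{diag}(\cot\theta_j)U^T$. Its eigenvalues increase with $j$, are bounded by $m$, and have gaps at least $\pi/m$. For $n\ge1$, \eqref{cot} gives
\[
U_{nj}\cot\theta_j=U_{nj}\cot x_n-U_{0j}/\sin x_n .
\]
So the only nonzero off-diagonal entries of $A$ are $A_{n0}=A_{0n}=-1/\sin x_n$. The first column of $U$ is an eigenvector with entries in $[1/m,1]$.

Let $\delta=m^{-2}$ and $I_n=[2\pi n/m,\,2\pi(n+1)/m-\delta]$. The boxes
\[
T_0=[\delta,2\delta]\times[\delta,2\pi-\delta],\quad T_n=[3\delta,2\pi-\delta]\times I_n,\quad Q_{\{0,n\}}=[2\delta,3\delta]\times I_n,
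\]
where $1\le n<m$, give a network bounded by $m^C$. Apply Lemma \ref{network} with $\xi_j(n)=m^{-1/2}U_{nj}$, so that $|\xi|=1$. For $1\le n\le m-\sqrt m$ and $J=m-n$, we have on $T_n$
\[
\iota(\xi_1+\dots+\xi_J)\ge\frac1{2\pi}\sum_{i=1}^{m-n}\frac1{\pi(i-\frac12)}\ge\frac{\log m}{40}.
\]
These wells cover $\T^2$ up to a set of measure $O(m^{-1/2})$. Now \eqref{transfer} gives \eqref{m2} with $K=(\log m)/50$.
\end{proof}

\section{Proof of the Torus Perturbation Proposition}\label{sec-torus}

\subsection{The perturbed metric}
We use coordinates in which $U$ is the identity. This changes Lebesgue measure by a bounded factor, which is harmless because $K$ is arbitrary. The function $g(\omega,\omega)$ is constant along the dense lines $x+t\omega$, hence constant, and we rescale $\omega$ to make it one. The geodesic equation reads $\omega\cdot\nabla(g\omega)=\frac12\nabla g(\omega,\omega)=0$. Therefore $c=g\omega$ is a constant covector, and $c\cdot\omega=1$.

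Let $r=1$ if $\cX=C(\T^d)$ and $r=2$ if $\cX=H_w$, so that $r\le d-1$. Choose covectors $\lambda_1,\dots,\lambda_r$ that annihilate $\omega$ and are orthonormal for the mean of $g^{-1}$ over $\T^d$. Put $\gamma_{aa'}=g^{-1}(\lambda_a,\lambda_{a'})$. Since $\omega$ is Diophantine, Fourier series give smooth functions $\Gamma_{aa'}$ with
\begin{equation}\label{cohom}
\omega\cdot\nabla\Gamma_{aa'}=\gamma_{aa'}-\delta_{aa'} .
\end{equation}

Fix $N\ge4$ and a model of height $K'$ on $\T^r$. Let $M\ge2$ bound $m$, $1/\kappa$, $|E_j|$, $\|W\|_{C^N}$ and $\|b_j\|_{C^N}$. In this section $C$ depends only on $g$, $U$ and $\omega$, the constants $C_N$ may also depend on $N$, and $O(\cdot)$ hides factors $M^{C_N}$. Let $q$ exceed a sufficiently large such power of $M$, and put $k=q^{N+3}$.

Let $\ell_a,n\in\Z^d$ be nearest to $q\lambda_a$ and $kc$, and put $c'=n/k$. The map
\[
\cL x=(\ell_1\cdot x,\dots,\ell_r\cdot x)
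\]
is a surjective homomorphism $\T^d\to\T^r$, so it preserves normalized Haar measure. Since $\lambda_1,\dots,\lambda_r,c$ are linearly independent, there is $\omega'=\omega+O(1/q)$ with $c'\cdot\omega'=1$ and $\ell_a\cdot\omega'=0$ for all $a$. The matrix
\[
\Theta=\omega c'^{\,T}+(1-\omega c^T)(1-\omega'c'^{\,T})
\]
satisfies $\Theta=1+O(1/q)$, $\Theta\omega'=\omega$ and $\Theta^Tc=c'$. Define
\[
g'=\Theta^Tg\,\Theta,\qquad V=q^2\,W\circ\cL,\qquad\tilde g=(1+k^{-2}V)^{-1}g' .
\]
Then $g'\omega'=c'$ and
\begin{equation}\label{metric-close}
\|\tilde g-g\|_{C^N}=O(1/q).
\end{equation}
We write $\Delta'$ and $\tilde\Delta$ for the Laplacians of $g'$ and $\tilde g$, and $S_\mu$ refers to $\tilde g$.

\subsection{Quasimodes}
Let $\varrho=\sqrt{\det g}$ and $e(x)=\varrho(x)^{-1/2}e^{in\cdot x}$. Put
\[
u_j=e\,z_j,\qquad z_j=b_j\circ\cL+\frac{iq^2}{2k}\sum_{a,a'}\Gamma_{aa'}\,(\partial_a\partial_{a'}b_j)\circ\cL .
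\]

\begin{lemma}[torus quasimodes]\label{torus-quasimodes}
Uniformly on $\T^d$,
\[
(\tilde\Delta+k^2+q^2E_j)u_j=-q^2e\cdot\big((-\Delta_y+W-E_j)b_j\big)\circ\cL+O(q).
\]
\end{lemma}

\begin{proof}
The function $c'\cdot x$ has the unit vector $\omega'$ as its $g'$-gradient, and $\sqrt{\det g'}$ is a constant multiple of $\varrho$. Hence
\[
(\Delta'+k^2)(ez_j)=e\,\big[2ik\,\omega'\cdot\nabla z_j+\varrho^{1/2}\Delta'(\varrho^{-1/2}z_j)\big].
\]
The derivative $\omega'\cdot\nabla$ annihilates functions of $\cL x$. By \eqref{cohom}, the two terms in brackets are therefore, up to $O(q)$,
\[
-q^2\sum_{a,a'}(\gamma_{aa'}-\delta_{aa'})(\partial_a\partial_{a'}b_j)\circ\cL\quad\text{and}\quad q^2\sum_{a,a'}\gamma_{aa'}(\partial_a\partial_{a'}b_j)\circ\cL .
\]
Their sum is $q^2(\Delta_yb_j)\circ\cL$. The formula for a conformal change gives
\[
\tilde\Delta u_j=(1+k^{-2}V)\Delta'u_j-\frac{d-2}{2k^2}\,g'^{\,-1}(dV,du_j)=\Delta'u_j-Vu_j+O(q).
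\]
Since $u_j=e\cdot b_j\circ\cL+O(q^2/k)$, the lemma follows.
\end{proof}

By Lemma \ref{torus-quasimodes}, \eqref{m1} and the spectral theorem, the part of $u_j$ with spectrum outside the window $|\mu-k^2-q^2E_j|<\kappa q^2$ has norm at most $Cm^{-2}+O(1/q)\le Cm^{-2}$. Put $\mu_J^*=k^2+q^2(E_J+\kappa)$. The windows with $j\le J$ lie below $\mu_J^*$, and the others lie above it. Summing over $j$, we find that $f=e\cdot B_m\circ\cL$ satisfies
\begin{equation}\label{torus-sums}
\|S_{\mu_J^*}f-e\cdot B_J\circ\cL\|_2\le C/m,\qquad1\le J\le m .
\end{equation}
For any $f$ with \eqref{torus-sums}, the maximum of these $m$ errors has $L^2$ norm at most $C$. So \eqref{m2} and Chebyshev's inequality give
\begin{equation}\label{torus-large}
|\{S^*f\le K'/C\}|\le C/K' .
\end{equation}

If $\cX=C(\T^d)$, take a model from Proposition \ref{circle-model}. Then $f=e\cdot b\circ\cL$ also satisfies \eqref{torus-sums}, and $\|f\|_\infty\le C$. For $K'$ large in terms of $K$, \eqref{torus-large} shows that $\tilde g\in\cO(\T^d,K)$. By \eqref{metric-close}, $\tilde g\to g$ in $C^N$ as $q\to\infty$.

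If $\cX=H_w$, take the model from Proposition \ref{planar-model} and let $q=m^{C_N}$, with the exponent so large that \eqref{metric-close} is at most $1/m$. Then $\mu_m^*\le m^{C_N}$. The function $f=S_{\mu_m^*}(e\cdot B_m\circ\cL)$ satisfies \eqref{torus-sums} and
\[
\|f\|_{H_w}\le Cw(\mu_m^*)^{1/2}=o(\log m),
\]
whereas $K'=(\log m)/50$. Hence $\tilde g\in\cO(\T^d,K)$ for large $m$, and $\tilde g\to g$ in $C^N$.

As $N$ is arbitrary, this proves Proposition \ref{torus-perturbation}.

\section{Proof of the Domain Perturbation Proposition}\label{sec-domain}

Fix $\Omega$, a Diophantine curve $(\omega,Y_0)$ and a disc $D$ as in Proposition \ref{domain-perturbation}. We may now move only the boundary. We therefore use exact solutions of the Helmholtz equation and arrange that their boundary values are small. Sections \ref{sec-lindstedt} and \ref{sec-rellich} contain two auxiliary lemmas, and the construction starts in Section \ref{sec-waves}.

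\subsection{Changing the rotation angle}\label{sec-lindstedt}
Given a counterclockwise parametrization $Y:\T\to\partial\Omega$ and $\rho\in(0,2\pi)$, let $v(\theta)$ be the unit vector pointing from $Y(\theta-\rho)$ to $Y(\theta)$. Let $\delta_-(\theta),\delta_+(\theta)\in(0,\pi)$ be the angles that $Y'(\theta)$ makes with $v(\theta)$ and with $v(\theta+\rho)$. The law of reflection is $\delta_-=\delta_+$.

\begin{lemma}[approximate reflection]\label{lindstedt}
For every $n$ there is a smooth family of parametrizations $Y_\epsilon$, defined for $|\epsilon|$ small and equal to $Y_0$ at $\epsilon=0$, such that $\delta_+-\delta_-=O(|\epsilon|^n)$ uniformly for the pair $(Y_\epsilon,\omega+\epsilon)$.
\end{lemma}

\begin{proof}
Let $X$ be the arclength parametrization of $\partial\Omega$, write $Y=X\circ s$, and let $G(t,t')=|X(t)-X(t')|$. With subscripts denoting derivatives,
\[
\cos\delta_--\cos\delta_+=G_2(s(\theta-\rho),s(\theta))+G_1(s(\theta),s(\theta+\rho))=:\mathcal R(s,\rho)(\theta).
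\]
Since $G(s(\theta),s(\theta+\rho))$ is periodic, we always have
\begin{equation}\label{mean-zero}
\int_\T s'\,\mathcal R(s,\rho)\,d\theta=0 .
\end{equation}
Let $\Lambda$ be the linearization of $\mathcal R$ in $s$ at $(s_0,\omega)$. Differentiating $\mathcal R(s_0,\omega)=0$ in $\theta$ gives $\Lambda s_0'=0$. It follows that
\[
s_0'\Lambda(s_0'\zeta)=P(\theta)-P(\theta-\omega),\qquad P(\theta)=p(\theta)\big(\zeta(\theta+\omega)-\zeta(\theta)\big),
\]
where $p(\theta)=G_{12}(s_0(\theta),s_0(\theta+\omega))\,s_0'(\theta)s_0'(\theta+\omega)$. We have $p>0$, because $G_{12}$ is the product of the sines of the angles at the ends of the chord divided by its length.

The left side can be made equal to any smooth function of mean zero. Indeed, by the Diophantine condition we can solve for $P$, add a constant so that $P/p$ has mean zero, and then solve for $\zeta$. Now suppose that $\mathcal R(s_\epsilon,\omega+\epsilon)=\epsilon^lF+O(|\epsilon|^{l+1})$, as is the case for $l=1$ and $s_\epsilon=s_0$. By \eqref{mean-zero}, $s_0'F$ has mean zero. So there is $\zeta$ with $\Lambda(s_0'\zeta)=-F$, and adding $\epsilon^ls_0'\zeta$ to $s_\epsilon$ increases $l$ by one.
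\end{proof}

\subsection{Small boundary values}\label{sec-rellich}
Write $\|\cdot\|_\partial$ for the $L^2$ norm on the boundary and $\nu$ for the outer unit normal.

\begin{lemma}[boundary to spectrum]\label{rellich}
The following holds uniformly for $\tilde\Omega\in\mathcal K$ near $\Omega$. Let $\lambda\ge1$ and $0<t\le\lambda$, and let $P$ be the Dirichlet spectral projection of $\tilde\Omega$ to $[\lambda^2-t,\lambda^2+t]$. For $u$ smooth on the closure of $\tilde\Omega$,
\begin{equation}\label{inside}
\|P(\Delta+\lambda^2)u\|_2\le t\|u\|_2+C\lambda\|u\|_\partial .
\end{equation}
If $(\Delta+\lambda^2)u=0$, then
\begin{equation}\label{outside}
\|u-Pu\|_2\le C\frac\lambda t\|u\|_\partial .
\end{equation}
\end{lemma}

\begin{proof}
Let $\zeta\in H^2\cap H_0^1$ and $F=(\Delta+\lambda^2)\zeta$. Green's formula gives
\begin{equation}\label{green}
\big|\langle(\Delta+\lambda^2)u,\zeta\rangle-\langle u,F\rangle\big|\le\|u\|_\partial\|\partial_\nu\zeta\|_\partial .
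\end{equation}
Put the origin in $\Omega$, so that $x\cdot\nu\ge1/C$ on $\partial\tilde\Omega$. Rellich's identity in the plane states that
\[
\int_{\partial\tilde\Omega}(x\cdot\nu)|\partial_\nu\zeta|^2=2\operatorname{Re}\int_{\tilde\Omega}(x\cdot\nabla\bar\zeta)\Delta\zeta=2\lambda^2\|\zeta\|_2^2+2\operatorname{Re}\int_{\tilde\Omega}(x\cdot\nabla\bar\zeta)F .
\]
Also $\|\nabla\zeta\|_2^2\le\lambda^2\|\zeta\|_2^2+\|\zeta\|_2\|F\|_2$. Hence $\|\partial_\nu\zeta\|_\partial\le C(\lambda\|\zeta\|_2+\|F\|_2)$. For \eqref{inside}, use \eqref{green} with unit vectors $\zeta$ in the range of $P$, for which $\|F\|_2\le t$. For \eqref{outside}, choose $\zeta$ in the range of $1-P$ with $F=u-Pu$, so that $\|\zeta\|_2\le\|F\|_2/t$.
\end{proof}

\subsection{Superpositions of plane waves}\label{sec-waves}
Fix $N\ge2$ and a model of height $K'$ from Proposition \ref{circle-model}. Let $q$ be an integer tending to infinity. From now on $C$ depends only on $\Omega$, the curve and $D$. The symbols $O$ and $o$ may also depend on $N$ and the model.

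Let $\rho$ be a multiple of $2\pi/q$ nearest to $\omega$, and let $Y=Y_{\rho-\omega}$ be given by Lemma \ref{lindstedt} with $n=2N+20$. With $v^\perp$ the counterclockwise rotation of $v$ by a right angle,
\begin{equation}\label{angles}
Y'(\theta)\cdot v(\theta)^\perp=|Y'|\sin\delta_-,\qquad Y'(\theta)\cdot v(\theta+\rho)^\perp=-|Y'|\sin\delta_+ .
\end{equation}
Differentiating the definition of $v$ thus gives $v'=\alpha v^\perp$ with $\alpha>0$. Define
\[
\Phi(x,\theta)=x\cdot v(\theta)-\int_0^\theta Y\cdot v',\qquad\eta(\theta)=Y(\theta)\cdot\big(v(\theta)-v(\theta+\rho)\big).
\]
Then $\Phi(x,\theta+2\pi)=\Phi(x,\theta)+2\pi I$ for a constant $I$. The mean $\ell$ of $\eta$ is the mean length of the chords, so $\ell\ge1/C$. Moreover
\begin{equation}\label{critical}
\Phi_\theta=\alpha\,(x-Y(\theta))\cdot v^\perp=\alpha\,(x-Y(\theta-\rho))\cdot v^\perp .
\end{equation}
So the critical points of $\Phi(x,\cdot)$ correspond to the lines through $x$.

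The difference $\Phi(Y(\theta),\theta+\rho)-\Phi(Y(\theta),\theta)$ has derivative $|Y'|(\cos\delta_+-\cos\delta_-)$ and mean $I\rho-\ell$. Hence it equals $I\rho-\ell+O(q^{-2N-20})$. Let $n_0$ be an integer nearest to $q^{N+10}I$. Choose $k=q^{N+10}+O(1)$ such that $n_0\rho-k\ell\equiv\pi/2$ modulo $2\pi$, and put
\[
\Psi(x,\theta)=k\Phi(x,\theta)+(n_0-kI)\theta .
\]
Then $n_0-kI=O(1)$, the function $e^{i\Psi}$ is periodic in $\theta$, and
\begin{equation}\label{quantization}
\Psi(Y(\theta),\theta+\rho)-\Psi(Y(\theta),\theta)\equiv\pi/2+O(1/k)\pmod{2\pi}.
\end{equation}

For an amplitude $a$ on $\T$ with $a^{(l)}=O(q^l)$ for $l\le6$, define
\[
\cI[a](x)=\sqrt{\frac k{2\pi}}\int_\T e^{i\Psi(x,\theta)}\alpha(\theta)^{1/2}a(\theta)\,d\theta .
\]
For $x\in D\cup\partial\Omega$ there are exactly two critical points $\theta_\pm(x)$, and they are uniformly nondegenerate. The method of stationary phase \cite[Theorem 7.7.5]{Hor2} gives
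\begin{equation}\label{stationary}
\cI[a](x)=\sum_\pm e_\pm(x)\Big(a+\frac{i\,a''}{2k\Phi_{\theta\theta}}\Big)\Big|_{\theta=\theta_\pm(x)}+O(q/k),
\end{equation}
where $e_\pm$ is the value at $\theta_\pm(x)$ of
\[
\alpha^{1/2}|\Phi_{\theta\theta}|^{-1/2}\exp\big(i\Psi+\tfrac{i\pi}4\operatorname{sgn}\Phi_{\theta\theta}\big).
\]
Indeed, the other terms of order $1/k$ involve at most one derivative of $a$, and the remainder is $O(q^4/k^2)$. Differentiating $\Phi_\theta(x,\theta_\pm(x))=0$ shows that
\begin{equation}\label{gradient}
\nabla\theta_\pm=-\alpha v^\perp/\Phi_{\theta\theta},\qquad|e_\pm|^2=|\nabla\theta_\pm| .
\end{equation}

At $x=Y(\theta)$ we label $\theta_-=\theta$ and $\theta_+=\theta+\rho$. By \eqref{angles} and \eqref{critical}, the second derivatives are $\Phi_{\theta\theta}=\pm\alpha(\theta_\pm)|Y'(\theta)|\sin\delta_\pm$. With \eqref{quantization}, this gives $e_+=-e_-+O(1/k)$. Writing $\gamma_\pm(\theta)$ for the two values of $1/(2|\Phi_{\theta\theta}|)$, we obtain
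\begin{equation}\label{boundary}
\begin{split}
\cI[a](Y(\theta))=e_-\Big(&a(\theta)-a(\theta+\rho)\\&-\frac ik\big(\gamma_-a''(\theta)+\gamma_+a''(\theta+\rho)\big)\Big)+O(q/k).
\end{split}
\end{equation}

\subsection{The perturbed boundary}
As $q\to\infty$, the functions $\gamma_-+\gamma_+$, $\eta$ and $\delta_\pm$ converge uniformly to smooth functions $\gamma_0$, $\eta_0$ and $\delta_0$ determined by the Diophantine curve. Let $\bar\gamma,\bar\eta>0$ be the means of $\gamma_0,\eta_0$, and let $\tau=\bar\gamma/\bar\eta$. By the Diophantine condition there are smooth $\Gamma$ and $\Xi$ with
\begin{equation}\label{cohom2}
\Gamma(\theta)-\Gamma(\theta+\omega)=\gamma_0-\bar\gamma,\qquad\Xi(\theta)-\Xi(\theta+\omega)=\eta_0-\bar\eta .
\end{equation}
Let $\tilde\Omega$ be the domain bounded by
\[
\tilde Y=Y+h\nu,\qquad h(\theta)=\frac{q^2}{k^2}\,\frac{\bar\gamma\,W(q\theta)}{2\sin\delta_0(\theta)} .
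\]
Since $\|h\|_{C^N}\to0$, we have $\tilde\Omega\in\mathcal K$ and $D\subset\tilde\Omega$ for large $q$. All spectral projections and norms now refer to $\tilde\Omega$. Define
\[
k_j=k-\frac{\tau q^2E_j}k,\qquad c_j(\theta)=\Gamma(\theta)b_j''(q\theta)+\tau E_j\Xi(\theta)b_j(q\theta),
\]
\[
a_j(\theta)=b_j(q\theta)+\frac{iq^2}kc_j(\theta),\qquad u_j(x)=\cI\big[e^{i(k_j-k)x\cdot v}a_j\big](x).
\]
The function $u_j$ is a superposition of the waves $e^{ik_jx\cdot v}$, so $(\Delta+k_j^2)u_j=0$.

\begin{lemma}[domain quasimodes]\label{domain-quasimodes}
For large $q$, the part of $u_j$ with spectrum outside the window $|\mu-k_j^2|\le\tau\kappa q^2$ has norm at most $C/m^2$.
\end{lemma}

\begin{proof}
Fix $\theta$. We have $u_j(\tilde Y(\theta))=\cI[e^{iz\cdot v}a_j](Y(\theta))$ with the constant vector
\[
z=k_j\tilde Y(\theta)-kY(\theta)=kh\nu-\frac{\tau q^2E_j}kY(\theta)+O(q^4/k^3)
\]
of size $O(q^2/k)$. Note that $\nu\cdot(v(\theta)-v(\theta+\rho))=\sin\delta_-+\sin\delta_+$, and that functions of $q\theta$ are invariant under the shift by $\rho$. Hence \eqref{boundary} gives
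\[
u_j(\tilde Y(\theta))=\frac{iq^2}k\,e_-\big(c_j(\theta)-c_j(\theta+\rho)+\bar\gamma Wb_j-\tau E_j\eta_0b_j-\gamma_0b_j''+o(1)\big),
\]
where $W$, $b_j$ and $b_j''$ are evaluated at $q\theta$. By \eqref{cohom2} and $\rho\to\omega$,
\[
c_j(\theta)-c_j(\theta+\rho)=(\gamma_0-\bar\gamma)b_j''+\tau E_j(\eta_0-\bar\eta)b_j+o(1).
\]
The bracket therefore equals $\bar\gamma(-b_j''+Wb_j-E_jb_j)+o(1)$. By \eqref{m1},
\[
\|u_j\|_\partial\le C\frac{q^2\kappa}{km^2}
\]
for large $q$. Now apply \eqref{outside} with $\lambda=k_j$ and $t=\tau\kappa q^2$.
\end{proof}

\subsection{A bounded test function}
The functions $u_j$ are large near the envelope of the lines. We replace them by bounded functions with nearly the same spectral components close to $k^2$.

The critical point $\theta_-(x)$, and with it $e_-(x)$, extends smoothly from $\partial\Omega$ to a neighbourhood independent of $q$, on which $1/C\le|\nabla\theta_-|\le C$. Fix a smooth $\chi$ compactly supported in that neighbourhood and equal to one near $\partial\Omega$. For $\phi\in C^\infty(\T)$ put
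\[
\mathcal W\phi=e_-\,\eta(\theta_-)\,\phi(q\theta_-),\qquad\cF\phi=\big(v(\theta_-)\cdot\nabla\chi\big)\,\mathcal W\phi .
\]
As a function on $\tilde\Omega$, $\cF\phi$ is continuous and compactly supported. By \eqref{gradient} and the coarea formula,
\begin{equation}\label{Fbounds}
\|\cF\phi\|_\infty\le C\|\phi\|_\infty,\qquad\|\cF\phi\|_2\le C\|\phi\|_2 .
\end{equation}

\begin{lemma}[bounded replacement]\label{replacement}
The spectral projection of $u_j-\cF b_j$ to the window $|\mu-k_j^2|\le q^3$ has norm $o(1)$.
\end{lemma}

\begin{proof}
Locally $\mathcal Wb_j=e^{ik\Phi(x,\theta_-)}\mathcal A$, where $\mathcal A$ is $|\nabla\theta_-|^{1/2}$ times a function of $\theta_-$. The gradient of $\Phi(x,\theta_-(x))$ is the unit field $v=v(\theta_-)$. By \eqref{gradient} we have $v\cdot\nabla\theta_-=0$, and $|\nabla\theta_-|v$ is a rotated gradient and hence divergence free. Thus $2v\cdot\nabla\mathcal A+\mathcal A\operatorname{div}v=0$, and
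\[
(\Delta+k_j^2)(\chi\mathcal Wb_j)=2ik_j\cF b_j+O(q^2).
\]
Next let $\dot u_j(x)=\cI[(x\cdot v)e^{i(k_j-k)x\cdot v}a_j](x)$. Then $(\Delta+k_j^2)\dot u_j=2ik_ju_j$, and trivially $\dot u_j=O(k^{1/2})$. By \eqref{boundary} and $kh=o(1)$,
\[
\dot u_j(\tilde Y(\theta))=e_-\eta(\theta)b_j(q\theta)+o(1)=\mathcal Wb_j(\tilde Y(\theta))+o(1).
\]
So $u=\dot u_j-\chi\mathcal Wb_j$ satisfies $\|u\|_\partial=o(1)$, $\|u\|_2=O(k^{1/2})$ and
\[
(\Delta+k_j^2)u=2ik_j(u_j-\cF b_j)+O(q^2).
\]
Apply \eqref{inside} with $\lambda=k_j$ and $t=q^3$, and divide by $2k_j$.
\end{proof}

\subsection{The partial sums}
We complete the proof of Proposition \ref{domain-perturbation}. Let $f=\cF b$ with $b$ from Proposition \ref{circle-model}, so that $\|f\|_\infty\le C$. The numbers $k_j^2=k^2-2\tau q^2E_j+o(1)$ decrease with $j$, with gaps at least $4\tau\kappa q^2-o(1)$. Put
\[
\Pi_J=S_{k_1^2+2\tau\kappa q^2}-S_{k_J^2-2\tau\kappa q^2}.
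\]
This projects to an interval that contains the windows of Lemma \ref{domain-quasimodes} with $j\le J$ and misses the others. For large $q$, the interval lies in all the windows of Lemma \ref{replacement}. These two lemmas, \eqref{Fbounds} and $\|b-B_m\|_2\le1/m$ give
\[
\Big\|\Pi_Jf-\sum_{j\le J}u_j\Big\|_2\le C/m .
\]
By \eqref{stationary}, we thus have on $D$
\begin{equation}\label{two-sheets}
\Pi_Jf=e_+B_J(q\theta_+)+e_-B_J(q\theta_-)+r_J,\qquad\big\|\max_J|r_J|\big\|_{L^2(D)}\le C,
\end{equation}
where $\theta_\pm$ are smooth branches on $D$ and $1/C\le|e_\pm|\le C$.

It remains to rule out cancellation between the two main terms. The two lines through a point of $D$ are transversal. So the map $x\mapsto(\theta_+,\theta_-)\in\T^2$ is injective on $D$, and by \eqref{gradient} its Jacobian is at least $1/C$ in modulus. Multiplication by $q$ preserves Haar measure. Hence the image of Lebesgue measure on $D$ under $(y_+,y_-)=(q\theta_+,q\theta_-)$ has density at most $C$.

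For $y_+$ outside the set in \eqref{m2}, choose $J=J(y_+)$ with $|B_J(y_+)|>K'$. Since $\|B_J\|_2\le2$, we have $|B_J(y_-)|\le\sqrt{K'}$ for all $y_-$ outside a set of measure $4/K'$. Also $\max_J|r_J|\le\sqrt{K'}$ outside a set of measure $C/K'$. By Fubini's theorem and \eqref{two-sheets},
\[
2S^*f\ge\max_J|\Pi_Jf|\ge K'/C-C\sqrt{K'}
\]
on $D$ outside a set of measure $C/K'$. If $K'$ is large in terms of $K$, it follows that $\tilde\Omega\in\cO(D,K)$ for all large $q$. Since $\|h\|_{C^N}\to0$ and $N$ is arbitrary, $\Omega$ lies in the closure of $\cO(D,K)$. \qed

\begin{thebibliography}{BDJST25}

\bibitem[AIN76]{AIN} Sh.~A. Alimov, V.~A. Il'in, and E.~M. Nikishin. Convergence problems of multiple trigonometric series and spectral decompositions I, II. \emph{Russian Math. Surveys} 31:6, 1976, and 32:1, 1977.

\bibitem[ALM16]{ALM} N. Anantharaman, M. L\'eautaud, and F. Maci\`a. Wigner measures and observability for the Schr\"odinger equation on the disk. \emph{Invent. Math.} 206, 2016.

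\bibitem[AM14]{AM} N. Anantharaman and F. Maci\`a. Semiclassical measures for the Schr\"odinger equation on the torus. \emph{J. Eur. Math. Soc.} 16, 2014.

\bibitem[BH11]{BH} A.~H. Barnett and A. Hassell. Boundary quasi-orthogonality and sharp inclusion bounds for large Dirichlet eigenvalues. \emph{SIAM J. Numer. Anal.} 49, 2011.

\bibitem[BDJST25]{BDJST} L. Becker, F. van Doorn, A. Jamneshan, R. Srivastava, and C. Thiele. Carleson operators on doubling metric measure spaces. arXiv preprint, 2025.

\bibitem[BJT26]{BJT} L. Becker, A. Jamneshan, and C. Thiele. Quantitative polynomial Wiener--Wintner theorems. arXiv:2601.03999, 2026.

\bibitem[Car66]{Car} L. Carleson. On convergence and growth of partial sums of Fourier series. \emph{Acta Math.} 116, 1966.

\bibitem[CdV77]{CdV1} Y. Colin de Verdi\`ere. Quasi-modes sur les vari\'et\'es riemanniennes. \emph{Invent. Math.} 43, 1977.

\bibitem[CdV87]{CdV2} Y. Colin de Verdi\`ere. Construction de laplaciens dont une partie finie du spectre est donn\'ee. \emph{Ann. Sci. \'Ecole Norm. Sup.} 20, 1987.

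\bibitem[Fef71]{Fef} C. Fefferman. The multiplier problem for the ball. \emph{Ann. of Math.} 94, 1971.

\bibitem[H\"or69]{Hor1} L. H\"ormander. On the Riesz means of spectral functions and eigenfunction expansions for elliptic differential operators. In \emph{Some Recent Advances in the Basic Sciences}, vol.~2, 1969.

\bibitem[H\"or83]{Hor2} L. H\"ormander. \emph{The Analysis of Linear Partial Differential Operators I}. Springer, 1983.

\bibitem[Hun68]{Hunt} R.~A. Hunt. On the convergence of Fourier series. In \emph{Orthogonal Expansions and their Continuous Analogues}. Southern Illinois Univ. Press, 1968.

\bibitem[Kat66]{Kato} T. Kato. \emph{Perturbation Theory for Linear Operators}. Springer, 1966.

\bibitem[KR60]{KR} J.~B. Keller and S.~I. Rubinow. Asymptotic solution of eigenvalue problems. \emph{Ann. Physics} 9, 1960.

\bibitem[KST82]{KST} C.~E. Kenig, R.~J. Stanton, and P.~A. Tomas. Divergence of eigenfunction expansions. \emph{J. Funct. Anal.} 46, 1982.

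\bibitem[Laz73]{Laz1} V.~F. Lazutkin. The existence of caustics for a billiard problem in a convex domain. \emph{Math. USSR Izv.} 7, 1973.

\bibitem[Laz93]{Laz2} V.~F. Lazutkin. \emph{KAM Theory and Semiclassical Approximations to Eigenfunctions}. Springer, 1993.

\bibitem[LM01]{LM} M. Levi and J. Moser. A Lagrangian proof of the invariant curve theorem for twist mappings. \emph{Proc. Sympos. Pure Math.} 69, 2001.

\bibitem[Lie20]{Lie} V. Lie. The polynomial Carleson operator. \emph{Ann. of Math.} 192, 2020.

\bibitem[Mea82]{Mea} C. Meaney. On almost-everywhere convergent eigenfunction expansions of the Laplace--Beltrami operator. \emph{Math. Proc. Cambridge Philos. Soc.} 92, 1982.

\bibitem[Mna22]{Mna} G. Mnatsakanyan. On almost-everywhere convergence of Malmquist--Takenaka series. \emph{J. Funct. Anal.} 282, 2022.

\bibitem[Ole75]{Ole} A.~M. Olevskii. \emph{Fourier Series with Respect to General Orthogonal Systems}. Springer, 1975.

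\bibitem[Ope26]{OAI} OpenAI. Almost-everywhere Fourier convergence in $L\log L$. Preprint, github.com/openai/math, 2026.

\bibitem[SZ89]{SZ} D. Salamon and E. Zehnder. KAM theory in configuration space. \emph{Comment. Math. Helv.} 64, 1989.

\bibitem[ZK21]{ZK} P. Zorin-Kranich. Maximal polynomial modulations of singular integrals. \emph{Adv. Math.} 386, 2021.

\end{thebibliography}

\end{document}
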